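\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.85in]{geometry}
\numberwithin{equation}{section}

\newcommand\PR{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\1{\mathbf{1}}
\newcommand\Err{\mathcal{R}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{Remark}

\title{\scshape The Edwards--Thouless criterion in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the approximation of period $q$ to the Anderson model on $\Z^d$, for any $d$ and any bounded, compactly supported single-site density. We prove that, with probability tending to one, every band has width $\exp(-\gamma q+O((1+\sqrt{\gamma q})\,q^{o(1)}))$, where $\gamma$ is a continuous non-random function of the energy. The same holds for the shift of every eigenvalue between periodic and anti-periodic boundary conditions. Localisation is not assumed, and the estimate is uniform over the whole spectrum, mobility edges included. We also show that $\gamma$ is positive exactly in the region of localisation. This establishes the criterion of Edwards and Thouless on the exponential scale, in both directions and for each level separately.
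\end{abstract}

\section*{Introduction}

Fix $d\geq1$ and let $\{V_\omega(x)\}_{x\in\Z^d}$ be independent random variables with a common bounded density $\rho$, supported in $[-M,M]$. The Anderson model is the operator
\begin{equation}\label{anderson}
H_\omega=\Delta+V_\omega\ \text{ on }\ell^2(\Z^d),\qquad (\Delta\psi)(x)=\sum_{i=1}^d\big(\psi(x-e_i)+\psi(x+e_i)\big).
\end{equation}
Identify the cube $[0,q-1]^d$ with the torus $\T=(\Z/q\Z)^d$. For $\varkappa\in\R^d$, the Floquet operator on $\ell^2(\T)$ is
\[
(H_q[\omega,\varkappa]\psi)(x)=\sum_{l=1}^d\big(e^{i\varkappa_l}\psi(x-e_l)+e^{-i\varkappa_l}\psi(x+e_l)\big)+V_\omega(x)\psi(x).
\]
Let $E^{(j)}_{\omega,\varkappa}$, $1\leq j\leq q^d$, be its eigenvalues in non-decreasing order, with normalised eigenvectors $\psi^{(j)}_{\omega,\varkappa}$. Repeating the potential of the cube periodically gives an operator on $\Z^d$ whose $j$-th band is the interval $B^{(j)}_{\omega,q}=\{E^{(j)}_{\omega,\varkappa}:\varkappa\in\R^d\}$. We write $b^{(j)}_{\omega,q}$ for its centre and $m$ for Lebesgue measure. When the boundary condition in the first direction is changed from periodic to anti-periodic, the $j$-th level moves by
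\[
\delta E^{(j)}_{\omega,q}=\big|E^{(j)}_{\omega,\pi e_1/q}-E^{(j)}_{\omega,0}\big|\leq m\big(B^{(j)}_{\omega,q}\big).
\]

Edwards and Thouless \cite{ET} proposed this shift as a test for localisation: it should be exponentially small in $q$ for localised states, and only for those. They applied the test numerically in dimensions two and three. For $d=1$, Haeming \cite{Haeming} proved that almost surely all the bandwidths are $e^{-(\gamma+o(1))q}$, where $\gamma$ is the Lyapunov exponent. The lower bound there comes from the trace of the transfer matrix, and every energy is localised.

For $d\geq2$ the main difficulty is again the lower bound. A level feels the boundary condition through paths which wind around the torus, and inside the spectrum their contributions have both signs. Below the spectrum there are no cancellations, and the Green function has an exact rate of decay by the work of Zerner \cite{Zerner}. For the problems which arise without positivity, see Sodin \cite[Section 4]{Sodin} and, on a strip, Goldsheid and Sodin \cite{GS}. Outside the region of localisation, Aizenman, Schenker, Friedrich and Hundertmark \cite{ASFH} exclude fast power-law decay of the fractional moments of the Green function. Such averages might be carried by rare samples, so this gives no bound for a typical level.

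We determine the size of every shift and every band, in every dimension. We begin with a definition of the Lyapunov exponent which needs no transfer matrices. Let $|x|$ and $|x|_1$ be the $\ell^\infty$ and $\ell^1$ distances from $x$ to $0$, in $\Z^d$ or in $\T$. Let $\Lambda_n(x)=\{y:|y-x|\leq n\}$ and $\Lambda_n=\Lambda_n(0)$. The least possible growth of a solution is measured by
\[
\Gamma_n(E)=\min\big\{\|\psi\|:\ \psi\in\ell^2(\Z^d),\ \psi(0)=1,\ (H_\omega-E)\psi=0\text{ on }\Lambda_n\big\}.
\]

\begin{prop}\label{lyapunov}
The limit $\gamma(E)=\lim_{n\to\infty}n^{-1}\E\log\Gamma_n(E)$ exists locally uniformly in $E\in\R$. It is finite, non-negative and continuous.
\end{prop}

We say that an event holds \emph{with overwhelming probability} (w.o.p.) if, for every $A$, its complement has probability $O(q^{-A})$. Our error term is
\begin{equation}\label{error}
\Err_q(E)=e^{C\sqrt{\log q}}\Big(1+\sqrt{\gamma(E)q}\Big).
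\end{equation}

\begin{thm}\label{main}
There is a constant $C=C(d,\rho)$ in \eqref{error} for which the following holds w.o.p. For every $j=1,\dots,q^d$, with $E=E^{(j)}_{\omega,0}$,
\[
e^{-\gamma(E)q-\Err_q(E)}\ \leq\ \delta E^{(j)}_{\omega,q}\ \leq\ m\big(B^{(j)}_{\omega,q}\big)\ \leq\ e^{-\gamma(E)q+\Err_q(E)}.
\]
\end{thm}

To turn this into a criterion we must identify the set where $\gamma$ is positive. Call $E\in\R$ \emph{localised} if there are $s\in(0,1)$ and $A,\mu>0$ such that
\begin{equation}\label{fm}
\E\,|(H_\omega-z)^{-1}(0,x)|^s\leq Ae^{-\mu|x|}
\end{equation}
for all $x\in\Z^d$ and all non-real $z$ in a neighbourhood of $E$. This is the condition of Aizenman and Molchanov \cite{AM}. It implies that the spectrum near $E$ is pure point with exponentially decaying eigenfunctions, as well as dynamical localisation, and it holds wherever the multi-scale analysis applies \cite{ASFH}.

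\begin{thm}\label{criterion}
An energy $E$ is localised if and only if $\gamma(E)>0$.
\end{thm}

The eigenvalues of $H_q[\omega,\varkappa]$ are $\frac{2\pi}{q}$-periodic and $2$-Lipschitz in each $\varkappa_l$, so $|b^{(j)}_{\omega,q}-E^{(j)}_{\omega,0}|\leq2\pi d/q$. Hence the three statements above and the Borel--Cantelli lemma yield the following.

\begin{cor}\label{corollary}
Almost surely,
\[
\lim_{q\to\infty}\ \max_{1\leq j\leq q^d}\Big|q^{-1}\log m\big(B^{(j)}_{\omega,q}\big)+\gamma\big(b^{(j)}_{\omega,q}\big)\Big|=0.
\]
Moreover, for each compact set $I$ of localised energies there is $c>0$ such that almost surely, for all large $q$ and all $j$,
\begin{align*}
\delta E^{(j)}_{\omega,q}&\leq e^{-cq}&&\text{if }E^{(j)}_{\omega,0}\in I,\\
\delta E^{(j)}_{\omega,q}&\geq \exp\big(-e^{C\sqrt{\log q}}\big)=\exp\big(-q^{o(1)}\big)&&\text{if }E^{(j)}_{\omega,0}\text{ is not localised}.
\end{align*}
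\end{cor}

\begin{rmk}
For $d\geq3$ and weak uniform disorder, the recent preprint \cite{OpenAI} gives an interval of purely absolutely continuous spectrum. There the second alternative of Corollary \ref{corollary} applies, while the first applies near the spectral edges. Our proofs do not use \cite{OpenAI}.
\end{rmk}

\begin{rmk}
For $d=1$, comparison with \cite{Haeming} shows that $\gamma$ is the usual Lyapunov exponent on the spectrum. The result of \cite{Haeming} also covers singular distributions, which we do not treat. Where $\gamma=0$ one expects the shifts to be bounded below by a power of $q$, and we do not prove this.
\end{rmk}

The same method controls the eigenvectors. In particular, it extends to all dimensions the result of \cite{Haeming} that one localisation centre serves for all Floquet numbers.

\begin{thm}\label{vectors}
There is a constant $C=C(d,\rho)$ in \eqref{error} for which the following holds w.o.p. For every $j$, let $E=E^{(j)}_{\omega,0}$ and let $\nu$ be a maximum point of $|\psi^{(j)}_{\omega,0}|$. Then for all $y\in\T$,
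\[
e^{-\gamma(E)|y-\nu|_1-\Err_q(E)}\leq\big|\psi^{(j)}_{\omega,0}(y)\big|\leq\sup_{\varkappa}\big|\psi^{(j)}_{\omega,\varkappa}(y)\big|\leq e^{-\gamma(E)|y-\nu|+\Err_q(E)}.
\]
\end{thm}

Theorems \ref{main} and \ref{vectors} rest on a two-sided estimate at a fixed energy.

\begin{prop}\label{green}
For each compact interval $J$ there is a constant $C$ in \eqref{error} such that w.o.p., uniformly in $E\in J$, the Green function $G=(H_q[\omega,0]-E)^{-1}$ satisfies
\begin{equation}\label{twosided}
e^{-\gamma(E)|x-y|_1-\Err_q(E)}\leq|G(x,y)|\leq e^{-\gamma(E)|x-y|+\Err_q(E)}\qquad\text{for all }x,y\in\T.
\end{equation}
\end{prop}

\begin{rmk}
We prove Proposition \ref{green} by showing that $-\log|G(x,y)|$ behaves like a first-passage time, although it is neither a minimum over paths nor monotone in the potential. Several ideas are then borrowed from first-passage percolation. The bound $e^{C\sqrt{\log q}}$ is modelled on the estimate for critical passage times of Chayes \cite{Chayes} and Kesten \cite[Remark 3]{Kesten}. Martingales were applied to passage times in \cite{Kesten}, and with randomly growing sets by Kesten and Zhang \cite{KZ}. The use of reflections to obtain a rate of convergence goes back to Alexander \cite{Alexander}. The step from a fixed energy to the eigenvalues uses spectral averaging, as in Simon and Wolff \cite{SW}.
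\end{rmk}

\emph{Structure.} In Sections \ref{sec:lower}--\ref{sec:uniform} we deduce Theorems \ref{main} and \ref{vectors} from the two propositions. Sections \ref{sec:metric}--\ref{sec:props} prove the propositions, using only Lemmas \ref{logder} and \ref{regular} from the earlier sections. Theorem \ref{criterion} is proved in Section \ref{sec:positivity}.

From now on $J$ is a compact interval containing $[-2d-M,2d+M]$, the energy $E$ lies in $J$, and $q$ is large. Constants depend only on $d,\rho,J$. All probability bounds are uniform in $E$ and in the sites and sets involved, so polynomially many events which hold w.o.p.\ may be intersected. We put
\[
K=(\log q)^2,\qquad w=e^{C\sqrt{\log q}},\qquad \gamma=\gamma(E),\qquad\Err=w(1+\sqrt{\gamma q}),
\]
where $C$ may increase from line to line. Note that $e^K$ exceeds every fixed power of $q$, and that $K\leq w$. We drop $\omega$ and regard $H[\varkappa]=H_q[\omega,\varkappa]$, $H=H[0]$ and $G=(H-E)^{-1}$ as functions of $V\in[-M,M]^\T$.

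\section{Lower bound.}\label{sec:lower}

Cancellations are controlled by an elementary fact about logarithmic derivatives. Write $\partial_y=\partial/\partial V(y)$.

\begin{lemma}\label{logder}
Let $F$ be a rational function of $V$ whose numerator and denominator have degree at most $k$ in $V(y)$. Then $\PR(|\partial_yF|>e^K|F|)\leq8k^2\|\rho\|_\infty e^{-K}$.
\end{lemma}

\begin{proof}
Fix the other variables. Either $F$ vanishes identically in $V(y)$, or $\partial_yF/F$ is a sum of at most $2k$ terms $\pm(V(y)-\zeta)^{-1}$ with $\zeta\in\mathbb C$. The modulus of this sum can exceed $e^K$ only if $V(y)$ lies within $2ke^{-K}$ of one of the $\zeta$.
\end{proof}

We call $V$ \emph{regular} (at $E$) if $E\notin\sigma(H)$ and
\begin{align}
|G(x,y)G(y,z)|&\leq e^K|G(x,z)|&&\text{for all }x,y,z\in\T,\label{R1}\\
\|\1_SG\1_S\varphi\|&\geq e^{-2K}\|\1_S\varphi\|&&\text{for all }\varphi\text{ and all }S\subset\T\text{ with }\#S\leq2d+1.\label{R2}
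\end{align}
Taking first $x=y=z$ and then $x=z$ in \eqref{R1} gives
\begin{equation}\label{apriori}
|G(x,y)|\leq e^K,\qquad\|G\|\leq q^de^K\leq e^{2K}.
\end{equation}
Let $H^-$ be obtained from $H$ by reversing the sign of the bonds between $\{x_1=q-1\}$ and $\{x_1=0\}$, and let $G^-=(H^--E)^{-1}$. Multiplication by $e^{i\pi x_1/q}$, $0\leq x_1<q$, conjugates $H^-$ to $H[\pi e_1/q]$.

\begin{lemma}\label{regular}
W.o.p.\ $V$ is regular and $\|G^-\|\leq e^{2K}$.
\end{lemma}

\begin{proof}
Almost surely $E\notin\sigma(H)$. By Cramer's rule $G(x,z)$ has degree at most one in each variable, and $\partial_yG(x,z)=-G(x,y)G(y,z)$. So Lemma \ref{logder} gives \eqref{R1}, and with it \eqref{apriori}. The same argument gives \eqref{apriori} for $G^-$, and for the Green function $G^S$ of the restriction of $H$ to $\T\setminus S$. By the Schur complement formula, the inverse of $\1_SG\1_S$ on $\ell^2(S)$ is $\1_S(H-E-\Delta G^S\Delta)\1_S$. Its norm is at most $Cq^de^K\leq e^{2K}$, which is \eqref{R2}.
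\end{proof}

The \emph{star} of a site $u$ consists of $u$ and its $2d$ nearest neighbours. The next lemma shows that a diagonal entry of the Green function must feel the boundary condition. Otherwise $H$ and $H^-$ would be gauge equivalent along a circle winding around the torus.

\begin{lemma}\label{twist}
W.o.p.\ $|G(x,x)-G^-(x,x)|\geq e^{-\gamma q-\Err}$ for every $x\in\T$.
\end{lemma}

\begin{proof}
Fix $x$ and let $F=G(x,x)-G^-(x,x)$. Since $G$ and $G^-$ are real symmetric,
\begin{align*}
\partial_yF&=G^-(x,y)^2-G(x,y)^2,\\
\partial_z\partial_yF&=2G(x,y)G(y,z)G(z,x)-2G^-(x,y)G^-(y,z)G^-(z,x).
\end{align*}
Apply Lemma \ref{logder} to $F$ and to each $\partial_yF$. We may then assume that $|\partial_yF|\leq e^K|F|$ and $|\partial_z\partial_yF|\leq e^{2K}|F|$ for all $y,z$. We may also assume that $V$ is regular and that \eqref{twosided} holds.

Let $U$ be the union of the stars of the sites on the circle $\{x+ne_1:n\in\Z\}$. For $y\in U$ we have $|x-y|_1\leq q/2+1$, so
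\[
\varepsilon:=\min_{y\in U}|G(x,y)|\geq e^{-\gamma q/2-\Err}.
\]
It suffices to show that $|F|>e^{-6K}\varepsilon^2$. Suppose not, and put $\theta(y)=G^-(x,y)/G(x,y)$. The bounds on the two derivatives become
\begin{equation}\label{gauge}
|\theta(y)^2-1|\leq e^{-5K},\qquad|G(y,z)-\theta(y)G^-(y,z)\theta(z)|\leq e^{-4K}\qquad(y,z\in U).
\end{equation}

Let $u$ lie on the circle and let $S$ be its star. Consider the vectors
\[
h=(H-E)\delta_u,\qquad\varphi=\theta(u)^{-1}\theta^{-1}(H^--E)\delta_u,
\]
where $\theta$ acts by multiplication. Both are supported in $S$ and have bounded norm, and $Gh=\delta_u=\theta G^-\theta\varphi$. By \eqref{gauge},
\[
\|\1_SG(\varphi-h)\|=\|\1_S(G-\theta G^-\theta)\varphi\|\leq Ce^{-4K},
\]
and \eqref{R2} gives $\|\varphi-h\|<1$. Since $h(u+e_1)=1$, it follows that
\[
\varphi(u+e_1)=\frac{H^-(u+e_1,u)}{\theta(u)\theta(u+e_1)}>0.
\]
The product of these numbers over the circle is $-\prod_u\theta(u)^{-2}<0$, a contradiction.
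\end{proof}

Let $Q(E)$ be the set of potentials which satisfy, at the energy $E$, the conclusions of Proposition \ref{green} and of Lemmas \ref{regular} and \ref{twist}. A potential never belongs to $Q(E)$ when $E$ is one of its own eigenvalues. We show that a change at one site repairs this.

\begin{lemma}\label{rankone}
W.o.p.\ the following holds. Let $H\psi=E\psi$ with $\|\psi\|=1$, and let $\nu$ be a maximum point of $|\psi|$. Then $\widetilde V=V+\lambda\1_{\{\nu\}}\in Q(E)$ for some $\lambda\in[-2M,2M]$, and the Green function $\widetilde G$ of $\widetilde V$ satisfies
\begin{equation}\label{eigenvector}
\psi=\lambda\psi(\nu)\widetilde G\delta_\nu,\qquad\lambda\widetilde G(\nu,\nu)=1.
\end{equation}
\end{lemma}

\begin{proof}
The set $\{(E,V):V\in Q(E)\}$ is Borel. For $x\in\T$, let $I_x$ be the set of $E\in J$ for which $Q(E)$ has conditional probability zero given $\{V(y)\}_{y\neq x}$. Then $I_x$ does not depend on $V(x)$, and $\PR(E\in I_x)\leq\PR(V\notin Q(E))$.

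Let $\mu_x$ be the spectral measure of $H$ and $\delta_x$. The spectral averaging formula \cite{SW} states that $\int_\R\mu_x(I)\,dV(x)=m(I)$ for every Borel set $I$. Consequently
\[
\E\,\mu_x(I_x)\leq\|\rho\|_\infty\int_J\PR(V\notin Q(E))\,dE,
\]
and by Markov's inequality, w.o.p.\ $\mu_x(I_x)<q^{-d}$ for all $x$. On the other hand, $\mu_\nu(\{E\})\geq|\psi(\nu)|^2\geq q^{-d}$. Thus $E\notin I_\nu$, which provides $\widetilde V$. Finally, \eqref{eigenvector} follows from $(\widetilde H-E)\psi=\lambda\psi(\nu)\delta_\nu$.
\end{proof}

Until the end of Section \ref{sec:uniform} we work on the event of Lemma \ref{rankone}, applied to $E=E^{(j)}_{\omega,0}$ and $\psi=\psi^{(j)}_{\omega,0}$. A tilde refers to the potential $\widetilde V$.

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
We have $H^-=\widetilde H^--\lambda\1_{\{\nu\}}$ and $\lambda^{-1}=\widetilde G(\nu,\nu)$. By the rank-one perturbation formula, $H^--E$ is invertible, with
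\[
(H^--E)^{-1}=\widetilde G^-+\frac{\widetilde G^-\1_{\{\nu\}}\widetilde G^-}{\widetilde G(\nu,\nu)-\widetilde G^-(\nu,\nu)}.
\]
Since $\widetilde V\in Q(E)$, the norm of the right-hand side is at most $e^{\gamma q+\Err}$. So every eigenvalue of $H[\pi e_1/q]$, and in particular the $j$-th, is at distance at least $e^{-\gamma q-\Err}$ from $E$.
\end{proof}

\section{Upper bound.}\label{sec:upper}

We first show that decay of $G$ alone controls $G_\varkappa=(H[\varkappa]-E)^{-1}$ for all $\varkappa$.

\begin{lemma}\label{floquet}
Let $V$ be regular, and suppose that $\varepsilon:=\max\{|G(y,z)|:|y-z|\geq q/2-1\}\leq e^{-5K}$. Then for all $\varkappa\in\R^d$ and $x,y\in\T$,
\[
\|G_\varkappa\|\leq e^{2K},\qquad|G_\varkappa(y,x)|\leq|G(y,x)|+e^{3K}\varepsilon,\qquad|G_\varkappa(x,x)-G(x,x)|\leq e^{5K}\varepsilon^2.
\]
\end{lemma}

\begin{proof}
Let $[v]\in(-q/2,q/2]^d$ be the representative of $v\in\T$, and set $\widehat G(y,z)=e^{i\varkappa\cdot[y-z]}G(y,z)$. We have $[v\pm e_l]=[v]\pm e_l$ unless both $|v|$ and $|v\pm e_l|$ are at least $q/2-1$. Therefore
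\[
(H[\varkappa]-E)\widehat G=1+N,
\]
where $|N(y,z)|\leq4d\varepsilon$, and $N(y,z)=0$ when $|y-z|<q/2-1$. In particular $\|N\|\leq e^K\varepsilon\leq\frac12$. So $G_\varkappa=\widehat G(1+N)^{-1}$ exists, and $\|G_\varkappa\|\leq2q^de^K\leq e^{2K}$ by \eqref{apriori}. The other two bounds follow from
\[
G_\varkappa=\widehat G-G_\varkappa N=\widehat G-\widehat GN+G_\varkappa N^2,
\]
together with $|(\widehat GN)(x,x)|\leq4dq^d\varepsilon^2$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Define $\varepsilon$ as in Lemma \ref{floquet} for the potential $\widetilde V$. By \eqref{twosided}, $\varepsilon\leq e^{-\gamma q/2+\Err}$. If $\varepsilon>e^{-5K}$, then $\gamma q\leq2\Err+10K$. After increasing $C$, the required bound then exceeds $m(J)$ and there is nothing to prove.

Suppose that $\varepsilon\leq e^{-5K}$. The vector $\varphi_\varkappa=\widetilde G_\varkappa\delta_\nu$ has norm at least $\|\widetilde H[\varkappa]-E\|^{-1}\geq1/C$. By \eqref{eigenvector},
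\[
(H[\varkappa]-E)\varphi_\varkappa=\lambda\big(\widetilde G(\nu,\nu)-\widetilde G_\varkappa(\nu,\nu)\big)\delta_\nu,
\]
so Lemma \ref{floquet} gives
\begin{equation}\label{quasimode}
\|(H[\varkappa]-E)\varphi_\varkappa\|\leq\eta\|\varphi_\varkappa\|,\qquad\eta:=e^{6K}\varepsilon^2\leq e^{-4K}.
\end{equation}
Thus $H[\varkappa]$ has an eigenvalue within $\eta$ of $E$. The operator $\widetilde H[\varkappa]$ has no eigenvalue in $(E-e^{-2K},E+e^{-2K})$, so by interlacing $H[\varkappa]$ has only one there, counted with multiplicity. It follows that the continuous function $\varkappa\mapsto|E^{(j)}_{\omega,\varkappa}-E|$ takes no value in $(\eta,e^{-2K})$. It vanishes at $\varkappa=0$, so it never exceeds $\eta$. Hence $m(B^{(j)}_{\omega,q})\leq2\eta\leq e^{-\gamma q+\Err}$.
\end{proof}

\section{Uniform localisation.}\label{sec:uniform}

\begin{proof}[Proof of Theorem \ref{vectors}]
By \eqref{eigenvector} and \eqref{apriori}, $|\psi(y)|\geq q^{-d/2}e^{-K}|\widetilde G(y,\nu)|$. The lower bound now follows from \eqref{twosided}.

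For the upper bound we keep the notation of the previous proof. If $\varepsilon>e^{-5K}$, the required bound is at least $1$ after increasing $C$. Otherwise, all eigenvalues of $H[\varkappa]$ except the $j$-th are at distance at least $e^{-2K}$ from $E$. By \eqref{quasimode}, the component of $\varphi_\varkappa/\|\varphi_\varkappa\|$ orthogonal to $\psi^{(j)}_{\omega,\varkappa}$ has norm at most $e^{2K}\eta\leq e^{3K}\varepsilon\leq\frac12$. Using Lemma \ref{floquet} once more,
\[
\big|\psi^{(j)}_{\omega,\varkappa}(y)\big|\leq2\frac{|\varphi_\varkappa(y)|}{\|\varphi_\varkappa\|}+2e^{3K}\varepsilon\leq C|\widetilde G(y,\nu)|+Ce^{3K}\varepsilon.
\]
Since $|y-\nu|\leq q/2$, this is at most $e^{-\gamma|y-\nu|+\Err}$ by \eqref{twosided}.
\end{proof}

\section{The Green function as a metric.}\label{sec:metric}

We turn to the proofs of Propositions \ref{lyapunov} and \ref{green}. The energy is now fixed. For regular $V$ define
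\[
T(x,y)=1-K^{-1}\log|G(x,y)|,
\]
and put $T\equiv0$ for all other $V$. By \eqref{R1} and \eqref{apriori}, $T$ is non-negative and symmetric, and it satisfies the triangle inequality. Its law is invariant under translations and signed permutations of the coordinates. Let $T(X,Y)$ be the minimum of $T$ over $X\times Y$, with $\min\varnothing=\infty$. For regular $V$,
\begin{equation}\label{blocks}
e^{K(1-T(X,Y))}\leq\|\1_XG\1_Y\|\leq e^{K(2-T(X,Y))}.
\end{equation}
A prime refers to a second potential $V'$. We fix the constant $a=10d^2$.

\begin{lemma}\label{metric}
Let $V$ and $V'$ be regular.
\begin{enumerate}
\item[\rm(i)] If $|x-y|\leq1$, then $T(x,y)\leq a$. In particular, $T\leq aq$ everywhere.
\item[\rm(ii)] Any $x,y$ are joined by a nearest-neighbour path, every site $u$ of which satisfies
\[
T(x,u)+T(u,y)\leq T(x,y)+a.
\]
\item[\rm(iii)] If $X,Y$ are disjoint and non-empty, and $V'=V$ outside $X\cup Y$, then $|T'(X,Y)-T(X,Y)|\leq a$.
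\item[\rm(iv)] If $V'=V$ outside $S$, then $T'(x,y)\geq\min\{T(x,y),\,T(x,S)+T(S,y)\}-a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{R2}, $T(x,x)\leq3$. Split the star of $x$ into $S_1\ni x$ and $S_2\neq\varnothing$, and let $h=(H-E)\delta_x$. Since $Gh=\delta_x$, we have $\1_{S_2}G\1_{S_2}h=-\1_{S_2}G\1_{S_1}h$. The left-hand side has norm at least $e^{-2K}$ by \eqref{R2}. So some entry of $\1_{S_2}G\1_{S_1}$ has modulus at least $e^{-3K}$, that is, $T(S_1,S_2)\leq4$. Starting from $S_1=\{x\}$ and adding one site at a time, we obtain $T(x,y)\leq8d$ for all nearest neighbours $x,y$. This implies (i).

(ii) The set of sites $u$ satisfying the stated inequality contains $x$. Let $S$ be the connected component of $x$ in this set, and suppose that $y\notin S$. The identity $\1_SG-G\1_S=G[H,\1_S]G$ expresses $G(x,y)$ as a sum of at most $2dq^d\leq e^K$ terms $\pm G(x,u)G(u',y)$. Here $u,u'$ are nearest neighbours, exactly one of which lies in $S$. The largest term satisfies $T(x,u)+T(u',y)\leq T(x,y)+2$. As $2+8d\leq a$, both $u$ and $u'$ satisfy the stated inequality. This contradicts the definition of $S$.

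(iii) Let $W=V'-V$, and let $g,g'$ be the compressions of $G,G'$ to $\ell^2(X\cup Y)$. The resolvent identity gives $g=(1+gW)g'=g'(1+Wg)$. Since $W$ commutes with $\1_X$,
\[
(1+gW)[\1_X,g'](1+Wg)=(1+gW)\1_Xg-g\1_X(1+Wg)=[\1_X,g].
\]
Now $\|[\1_X,g]\|=\|\1_XG\1_Y\|$, so $\|\1_XG\1_Y\|\leq e^{5K}\|\1_XG'\1_Y\|$. By \eqref{blocks}, $T'(X,Y)\leq T(X,Y)+6$. Then exchange $V$ and $V'$.

(iv) From $G'=G-GWG+GWG'WG$ we get
\[
|G'(x,y)|\leq|G(x,y)|+e^{3K}\|\1_SG\delta_x\|\,\|\1_SG\delta_y\|.
\]
By \eqref{blocks} this proves (iv), with $7$ in place of $a$.
\end{proof}

Part (iii) says that the cost of crossing a separating shell is almost determined by the potential in the shell. Accordingly, for disjoint non-empty $X,Y$ we define
\[
\overline T(X,Y)=\max\{T'(X,Y):V'\text{ is regular and }V'=V\text{ outside }X\cup Y\},
\]
with $\max\varnothing=0$. By \eqref{apriori} the regular potentials form a compact set, and $T$ is continuous on it. So $\overline T(X,Y)$ is a Borel function of the potential outside $X\cup Y$. We have
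\begin{equation}\label{intrinsic}
T(X,Y)\leq\overline T(X,Y)\ \text{ always},\qquad\overline T(X,Y)\leq T(X,Y)+a\ \text{ for regular }V.
\end{equation}

\section{The correlation length.}\label{sec:length}

An event is said to occur $k$ times disjointly at $V$ if there are disjoint sets $S_1,\dots,S_k\subset\T$ such that, for each $i$, every potential equal to $V$ on $S_i$ belongs to the event. By the van den Berg--Kesten--Reimer inequality, a Borel event $\mathcal E$ occurs $k$ times disjointly with probability at most $\PR(\mathcal E)^k$. No monotonicity is required; see \cite{Reimer}, and \cite{AGH} for $k$ events and real variables.

\begin{lemma}\label{shells}
Let $X,Y\subset\T$, $s\geq0$ and $p\geq q^{-3d}$. If $\PR(T(X,Y)\leq s)\geq p$, then w.o.p.\ $T(X,Y)\leq4(s+2a)K/p$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that $\overline T(X',Y')>s+a$ for some disjoint $X'\supset X$ and $Y'\supset Y$. By \eqref{intrinsic}, a regular $V\in\mathcal E$ has $T(X,Y)>s$. Hence $\PR(\mathcal E)\leq1-p/2$ by Lemma \ref{regular}.

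Let $\beta=s+2a$ and $k=\lceil2K/p\rceil$, and suppose that $T(X,Y)\geq(k+1)\beta$. For $1\leq i\leq k$ put
\[
X_i=\{u:T(X,u)\leq i\beta\}\supset X,\qquad Y_i=\{u:T(X,u)\geq(i+1)\beta\}\supset Y.
\]
The triangle inequality gives $\overline T(X_i,Y_i)\geq T(X_i,Y_i)\geq\beta>s+a$. The left-hand side depends only on the potential in $\T\setminus(X_i\cup Y_i)$, and these $k$ sets are disjoint. So $\mathcal E$ occurs $k$ times disjointly, which has probability at most $(1-p/2)^k\leq e^{-K}$.
\end{proof}

We now find a length below which $T$ is at most $q^{o(1)}$, and beyond which $T$ is bounded below. This length may exceed the size of the torus, which is how all energies are treated at once.

\begin{lemma}\label{length}
There are $w_0=e^{C\sqrt{\log q}}$ and a non-random integer $\xi=\xi(E,q)\geq1$ such that w.o.p., for all $x,y\in\T$,
\begin{equation}\label{tame}
T(x,y)\leq w_0\ \text{ if }|x-y|\leq\xi,\qquad T(x,y)\geq10a\ \text{ if }|x-y|>\xi.
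\end{equation}
\end{lemma}

\begin{proof}
Let $p_0=22^{-d}e^{-1}$, and for integers $1\leq r\leq q/10$ let
\[
p(r)=\PR\big(T(\Lambda_r,\Lambda_{3r}^{\mathsf c})\leq23a\big).
\]
Let $r_*$ be the least such $r$ with $p(r)\leq p_0$. If there is none, let $r_*=\lfloor q/10\rfloor+1$. Put $k=\lceil K\rceil$ and $\xi=9kr_*$.

\emph{The first inequality.} Let $t(r)=\max_{|x-y|\leq r}T(x,y)$, and note that $t(lr)\leq l\,t(r)$ for integers $l\geq1$. Take integers $1\leq r\leq R<r_*$ and $0\leq n\leq R$. With probability at least $p_0/2$, the potential is regular and $T(x,y)\leq23a$ for some $x\in\Lambda_R$ and $y\notin\Lambda_{3R}$. The path of Lemma \ref{metric}(ii) then contains a site $u$ with $|u-x|=n$ and $T(x,u)\leq24a$.

Cover $\Lambda_R$ by at most $C(R/r)^d$ boxes of radius $r$. Cover the sphere $\{v:|v|=n\}$ in the same way, with centres on the sphere. By the union bound, there are non-random $z$ and $v$, with $|v|=n$, such that
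\[
\PR\big(T(\Lambda_r(z),\Lambda_{2r}(z+v))\leq24a\big)\geq c(r/R)^{2d}.
\]
By symmetry this holds for every $z\in\T$, and with $v$ replaced by any signed permutation $v'$ of $v$. Lemma \ref{shells} and the triangle inequality show that w.o.p., for all these $r,R,n,z,v'$,
\[
T(z,z+v')\leq3t(r)+CK(R/r)^{2d}.
\]
Each vector $\pm2ne_i$ is a sum of two signed permutations of $v$. Each vector in $\Lambda_R$ is within distance one of a sum $\sum_{i=1}^d\pm2n_ie_i$ with $0\leq n_i\leq R$. Therefore w.o.p.
\begin{equation}\label{recursion}
t(R)\leq6d\,t(r)+CK(R/r)^{2d}\qquad\text{for all }1\leq r\leq R<r_*.
\end{equation}
Let $L=\lceil e^{\sqrt{\log q}}\rceil$ and iterate \eqref{recursion} with $r=\lceil R/L\rceil$. After $\lceil\sqrt{\log q}\rceil$ steps we reach $t(1)\leq a$. Thus for $R<r_*$,
\[
t(R)\leq(6d)^{\lceil\sqrt{\log q}\rceil}\big(a+CKL^{2d}\big)\leq w.
\]
Finally $t(\xi)\leq18k\,t(\max\{r_*-1,1\})\leq w$.

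\emph{The second inequality.} If $r_*>q/10$, then $\xi>q/2$ and there is nothing to prove. Otherwise let $r=r_*$. Call a site $z$ \emph{open} if $\overline T(\Lambda_r(z),\Lambda_{3r}(z)^{\mathsf c})\leq23a$. This event depends only on the potential in $\Lambda_{3r}(z)$, and by \eqref{intrinsic} it has probability at most $p_0$.

Suppose that $V$ is regular, $|x-y|>\xi$ and $T(x,y)<10a$. Any two sites on the path of Lemma \ref{metric}(ii) have $T\leq22a$, and the path has diameter greater than $6r$. By \eqref{intrinsic}, every site within distance $r$ of the path is open.

Let $u_1=x$, and let $u_{i+1}$ be the site which follows the last visit of the path to $\Lambda_{8r}(u_i)$. Since $|x-y|>9kr$, this defines $u_1,\dots,u_k$. Their mutual distances exceed $8r$, and $|u_{i+1}-u_i|\leq9r$. Fix a maximal set $\mathcal N\subset\T$ with mutual distances greater than $r$, and choose $z_i\in\mathcal N$ within distance $r$ of $u_i$. Then all the $z_i$ are open, the boxes $\Lambda_{3r}(z_i)$ are disjoint, and $|z_{i+1}-z_i|\leq11r$. A box of radius $11r$ contains at most $22^d$ points of $\mathcal N$. So such a sequence exists with probability at most $q^d(22^dp_0)^k\leq q^de^{-K}$.
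\end{proof}

\section{Concentration.}\label{sec:concentration}

The next lemma bounds the fluctuations of $T$ in terms of $T$ itself, without reference to $|x-y|$. This is the source of the factor $\sqrt{\gamma q}$ in \eqref{error}.

\begin{lemma}\label{concentration}
W.o.p.\ $|T(x,y)-\E T(x,y)|\leq w\sqrt{1+T(x,y)}$ for all $x,y\in\T$.
\end{lemma}

\begin{proof}
Call $V$ \emph{tame} if it is regular and satisfies \eqref{tame}. This holds w.o.p. The tame potentials form a compact set, so all the objects below are Borel. Fix $x,y$. We reveal the potential on sets which approximate the balls of $T$ around $x$. Let $A_{-1}=\varnothing$, $A_0=\Lambda_\xi(x)$, and for $k\geq0$,
\[
A_{k+1}=A_k\cup\bigcup\big\{\Lambda_\xi(z):\ T'(x,z)\leq k\text{ for some tame }V'\text{ with }V'=V\text{ on }A_k\big\}.
\]
Let $\mathcal F_k$ be generated by $A_k$ and the potential on $A_k$. By induction, a potential equal to $V$ on $A_k$ produces the same sets $A_0,\dots,A_{k+1}$. Hence $(\mathcal F_k)_{k\geq-1}$ is a filtration, $A_{k+1}$ is $\mathcal F_k$-measurable, and given $\mathcal F_k$ the potential outside $A_k$ has its original product law.

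\begin{claim}\label{balls}
For tame $V$ and $k\geq0$,
\[
\{u:T(x,u)\leq k+2a\}\subset A_k\subset\{u:T(x,u)\leq k+a+w_0\}.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{balls}]
For $k=0$ this follows from \eqref{tame}. Assume it for $k$, so that $T(x,A_k^{\mathsf c})>k+2a$. For $z$ and $V'$ as in the definition of $A_{k+1}$, Lemma \ref{metric}(iv) with $S=A_k^{\mathsf c}$ gives $T(x,z)\leq k+a$. With \eqref{tame}, this proves the second inclusion for $k+1$.

Now let $T(x,u)\leq k+1+2a$. If $k<a$, then $T(x,u)<10a$ and $u\in A_0$. If $T(x,u)\leq k$, take $z=u$ and $V'=V$. In the remaining case $T(x,x)\leq k<T(x,u)$. By Lemma \ref{metric}(i), the path from $x$ to $u$ in Lemma \ref{metric}(ii) contains a site $z$ with $k-a<T(x,z)\leq k$. Then $T(z,u)<4a+1<10a$, so $u\in\Lambda_\xi(z)\subset A_{k+1}$.
\end{proof}

Let $Z=T(x,y)$ and $S_k=A_k\setminus A_{k-1}$. Let $F_k$ be the maximum of $T'(x,y)$ over the tame $V'$ equal to $V$ outside $S_k$, with $\max\varnothing=0$. We show that
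\begin{equation}\label{layer}
|Z-F_k|\leq w_0+a\qquad\text{for tame }V.
\end{equation}
By Claim \ref{balls}, $T(x,\cdot)$ oscillates by at most $w_0$ on $S_k$. The triangle inequality then gives $Z\leq T(x,S_k)+T(S_k,y)+w_0$. By Lemma \ref{metric}(iv), $T'(x,y)\geq Z-w_0-a$ for every $V'$ in the definition of $F_k$. Such a $V'$ produces the same set $S_k$, so $V$ and $V'$ may be exchanged. This proves \eqref{layer}.

Write $\E_k=\E[\,\cdot\,|\mathcal F_k]$, and let $\chi$ be the indicator of the tame potentials. Given $\mathcal F_{k-1}$, the variable $F_k$ depends only on the potential outside $A_k$, so $\E_kF_k=\E_{k-1}F_k$. Consequently
\[
\E_nZ-\E Z=\sum_{k=0}^n(\E_k-\E_{k-1})\big[(Z-F_k)\chi\big]+\sum_{k=0}^n(\E_k-\E_{k-1})\big[(Z-F_k)(1-\chi)\big].
\]
The first sum is a martingale whose increments are bounded by $2(w_0+a)$, by \eqref{layer}. Each term of the second sum has $L^1$ norm at most $2aq\,\E(1-\chi)$. By the inequalities of Azuma and Markov, w.o.p., for all $0\leq n\leq aq$,
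\begin{equation}\label{azuma}
|\E_nZ-\E Z|\leq2(w_0+a)\sqrt{2(n+1)K}+1,\qquad aq\,\E_n(1-\chi)\leq1.
\end{equation}

Let $V$ be tame and satisfy \eqref{azuma}, and take $n=\lceil Z\rceil$. Let $V'$ be tame and equal to $V$ on $A_n$. By Claim \ref{balls}, both $T(x,A_n^{\mathsf c})$ and $T'(x,A_n^{\mathsf c})$ exceed $Z+2a$. Applying Lemma \ref{metric}(iv) in both directions gives $|T'(x,y)-Z|\leq a$. Hence $|\E_nZ-Z|\leq a+1$ at $V$, and the lemma follows from \eqref{azuma}.
\end{proof}

\section{Propositions \ref{lyapunov} and \ref{green}.}\label{sec:props}

For $\alpha,\beta\geq0$ write $\alpha\preceq\beta$ if $\sqrt\alpha\leq\sqrt\beta+w$, and $\alpha\simeq\beta$ if also $\beta\preceq\alpha$. Up to the constant in $w$, the relation $\alpha\simeq\beta$ is equivalent to $|\alpha-\beta|\leq w(1+\sqrt\beta)$. A bounded number of such relations may be chained or added, and they are preserved under taking minima.

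Let $D(v)=K\,\E T(0,v)$ for $v\in\T$. This function is subadditive and invariant under signed permutations, and it changes by at most $aK$ between neighbouring sites. By Lemma \ref{concentration}, w.o.p.\ $V$ is regular and
\begin{equation}\label{typical}
KT(x,y)\simeq D(y-x)\qquad\text{for all }x,y\in\T.
\end{equation}
For integers $0\leq n\leq q/2$ let $D_n=\min_{|v|\geq n}D(v)$.

\begin{lemma}\label{additive}
We have $D(ne_1)\simeq D_n$ for $n\leq q/2$, and $D_{n+l}\simeq D_n+D_l$ for $n+l\leq q/2$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{metric}(ii) to one regular potential satisfying \eqref{typical}. It shows that whenever $|v|\geq n$, there is $u$ with
\[
|u|=n,\qquad D(u)+D(v-u)\preceq D(v).
\]
Taking $v$ to attain $D_{n+l}$ gives $D_n+D_l\preceq D_{n+l}$. Taking $v$ to attain $D_n$ gives $D(u)\preceq D_n$. As $2ne_1$ is a sum of two signed permutations of this $u$, for $2n\leq q/2$ we obtain
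\[
D_{2n}\leq D(2ne_1)\leq2D(u)\preceq2D_n\preceq D_{2n}.
\]
This is the first assertion for even integers. For odd ones use $D_{2n}\leq D_{2n+1}\leq D((2n+1)e_1)\leq D(2ne_1)+aK$. Finally, $D_{n+l}\leq D(ne_1)+D(le_1)\simeq D_n+D_l$.
\end{proof}

We next compare $D_n$ with $\Gamma_n$, which does not involve $q$. The functions on $\Z^d$ which solve the eigenvalue equation on $\Lambda_n$ form the orthogonal complement of $(H_\omega-E)\ell^2(\Lambda_n)$. Hence
\begin{equation}\label{dual}
\Gamma_n^{-1}=\min\{\|(H_\omega-E)\varphi-\delta_0\|:\varphi\in\ell^2(\Lambda_n)\}.
\end{equation}
The operator $H_\omega-E$ is injective on finitely supported functions, as one sees next to a point of the support with largest first coordinate. So $\Gamma_n^{-1}$ is continuous in $E$ and in the potential on $\Lambda_n$. Moreover,
\begin{equation}\label{crude}
1\leq\Gamma_n\leq e^{Cn}\qquad(n\geq1).
\end{equation}
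For the upper bound, set $\psi=\delta_0$ on $\{x:x_1\in\{0,1\}\}$, solve the equation recursively in $x_1$, and restrict the solution to $\Lambda_{n+1}$.

\begin{proof}[Proof of Proposition \ref{lyapunov}]
Let $q\geq2n+3$. Then $\Lambda_{n+1}$ embeds in $\T$, so we may use $H$ in place of $H_\omega$ in \eqref{dual} without changing the law of $\Gamma_n$. Let $V$ be regular and $g=G\delta_0$. Every $\varphi\in\ell^2(\Lambda_n)$ satisfies
\[
\|\1_{\Lambda_n^{\mathsf c}}g\|\leq\|\varphi-g\|\leq e^{2K}\|(H-E)\varphi-\delta_0\|,
\]
while $\varphi=\1_{\Lambda_n}g$ gives $\|(H-E)\varphi-\delta_0\|\leq C\|\1_{\Lambda_n^{\mathsf c}}g\|$. By \eqref{blocks}, $|\log\Gamma_n-KT(0,\Lambda_n^{\mathsf c})|\leq CK$. Together with \eqref{typical} and Lemma \ref{additive}, this yields
\begin{equation}\label{growth}
\log\Gamma_n\simeq D_{n+1}\simeq D_n\qquad\text{w.o.p.}
\end{equation}
By \eqref{crude} and $D_n\leq aKq$, the exceptional event is negligible in expectation. Thus $\tau_n:=\E\log\Gamma_n\simeq D_n$.

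Given $n,l\geq1$, take $q=2(n+l)+q_0$ with a large constant $q_0$. Lemma \ref{additive} gives
\begin{equation}\label{almost}
\big|\sqrt{\tau_{n+l}}-\sqrt{\tau_n+\tau_l}\big|\leq e^{C\sqrt{\log(n+l)}}.
\end{equation}
In particular $|\sqrt{\tau_{2n}/(2n)}-\sqrt{\tau_n/n}|\leq(2n)^{-1/2}e^{C\sqrt{\log(2n)}}$. Sum this along the sequence $2^kn$, using $\sqrt{\log(2^kn)}\leq\sqrt{\log n}+\sqrt k$. We find that $\gamma_n=\lim_k\tau_{2^kn}/(2^kn)$ exists, and that
\[
\big|\sqrt{\gamma_n}-\sqrt{\tau_n/n}\big|\leq Cn^{-1/2}e^{C\sqrt{\log n}}.
\]
Applying \eqref{almost} to $2^kn$ and $2^kl$ gives $(n+l)\gamma_{n+l}=n\gamma_n+l\gamma_l$. So $\gamma_n=\gamma_1=:\gamma$ for every $n$, and
\begin{equation}\label{rate}
\big|\sqrt{\tau_n}-\sqrt{\gamma n}\big|\leq Ce^{C\sqrt{\log n}}.
\end{equation}
The functions $\tau_n/n$ are non-negative, continuous and uniformly bounded on $J$, and by \eqref{rate} they converge uniformly to $\gamma$. The interval $J$ was arbitrary.
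\end{proof}

\begin{proof}[Proof of Proposition \ref{green}]
By \eqref{rate} and Lemma \ref{additive}, $D(ne_1)\simeq D_n\simeq\tau_n\simeq\gamma n$ for $1\leq n\leq(q-3)/2$. Since $D$ changes by at most $aK$ in one step, $D(ne_1)\simeq D_n\simeq\gamma n$ for all $0\leq n\leq q/2$. Hence, for every $v\in\T$,
\[
\gamma|v|\preceq D_{|v|}\leq D(v)\leq\sum_{i=1}^dD(v_ie_i)\preceq\gamma|v|_1.
\]
Now \eqref{twosided} follows from \eqref{typical}, because $-\log|G|=KT-K$ and $|v|_1\leq dq$.
\end{proof}

\section{Positivity of the Lyapunov exponent.}\label{sec:positivity}

Let $G_n(z)$ be the resolvent of the restriction of $H_\omega$ to $\Lambda_n\subset\Z^d$. We use two results of \cite{ASFH}. The first \cite[Lemma 2.1]{ASFH} is that $\E|G_n(z)(x,y)|^s\leq C_s$ for $0<s<1$, uniformly in $n,x,y$ and $z\in\mathbb C$. The second \cite[Theorem 1.2]{ASFH} applies to our distributions for any $s<\frac14$, and we take $s=\frac15$. It provides $C_0=C_0(d,\rho)$ with the following property: for fixed $n\geq1$, the bound \eqref{fm} holds, with the same constants, for all non-real $z$ such that
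\begin{equation}\label{finitevolume}
C_0n^{2(d-1)}\sum_{|u|=n}\E|G_n(z)(0,u)|^{1/5}\leq\tfrac12.
\end{equation}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $E$ is localised. Let $g=(H_\omega-E-i\eta)^{-1}\delta_0$ with small $\eta>0$, and take $\varphi=\1_{\Lambda_n}g$ in \eqref{dual}. This gives $\Gamma_n^{-1}\leq\eta\|g\|+C\|\1_{\Lambda_n^{\mathsf c}}g\|$. Raise both sides to the power $s$, take expectations using \eqref{fm}, and let $\eta\to0$. We obtain $\E\Gamma_n^{-s}\leq A'e^{-\mu n/2}$, with $A'$ independent of $n$. By Jensen's inequality, $\gamma\geq\mu/(2s)>0$.

Conversely, suppose that $\gamma>0$. Let $\varphi\in\ell^2(\Lambda_{n-1})$ be the minimiser in \eqref{dual} for $\Gamma_{n-1}$. By injectivity and compactness, $\|\varphi\|$ is bounded by a non-random constant $C_n$. The vector $(H_\omega-z)\varphi$ is supported in $\Lambda_n$, so
\[
\varphi-G_n(z)\delta_0=G_n(z)\big((H_\omega-z)\varphi-\delta_0\big).
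\]
For $|u|=n$ we have $\varphi(u)=0$, and therefore
\[
|G_n(z)(0,u)|\leq\|G_n(z)\|\big(\Gamma_{n-1}^{-1}+C_n|z-E|\big).
\]
Since $\E\|G_n(z)\|^{2/5}\leq Cn^{2d}$, the Cauchy--Schwarz inequality gives
\[
\E|G_n(z)(0,u)|^{1/5}\leq Cn^d\Big(\E\Gamma_{n-1}^{-2/5}+(C_n|z-E|)^{2/5}\Big)^{1/2}.
\]
By \eqref{growth} and \eqref{rate} with $q=2n+1$, we have $\Gamma_{n-1}\geq e^{\gamma n/2}$ w.o.p. As $\Gamma_{n-1}\geq1$ always, $\E\Gamma_{n-1}^{-2/5}$ decays faster than any power of $n$. Fixing $n$ large, we obtain \eqref{finitevolume} for all $z$ close enough to $E$. So $E$ is localised.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993), 245--278.

\bibitem{ASFH} M. Aizenman, J. H. Schenker, R. M. Friedrich and D. Hundertmark, \emph{Finite-volume fractional-moment criteria for Anderson localization}, Comm. Math. Phys. 224 (2001), 219--253; arXiv:math-ph/9910022.

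\bibitem{Alexander} K. S. Alexander, \emph{A note on some rates of convergence in first-passage percolation}, Ann. Appl. Probab. 3 (1993), 81--90.

\bibitem{AGH} R. Arratia, S. Garibaldi and A. W. Hales, \emph{The van den Berg--Kesten--Reimer operator and inequality for infinite spaces}, Bernoulli 24 (2018), 433--448; arXiv:1508.05337.

\bibitem{Chayes} L. Chayes, \emph{On the critical behavior of the first passage time in $d\geq3$}, Helv. Phys. Acta 64 (1991), 1055--1071.

\bibitem{ET} J. T. Edwards and D. J. Thouless, \emph{Numerical studies of localization in disordered systems}, J. Phys. C 5 (1972), 807--820.

\bibitem{GS} I. Goldsheid and S. Sodin, \emph{Lower bounds on Anderson-localised eigenfunctions on a strip}, arXiv:2012.03017.

\bibitem{Haeming} L. Haeming, \emph{On the bandwidths of periodic approximations to discrete Schr\"odinger operators}, arXiv:2208.01646.

\bibitem{Kesten} H. Kesten, \emph{On the speed of convergence in first-passage percolation}, Ann. Appl. Probab. 3 (1993), 296--338.

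\bibitem{KZ} H. Kesten and Y. Zhang, \emph{A central limit theorem for ``critical'' first-passage percolation in two dimensions}, Probab. Theory Related Fields 107 (1997), 137--160.

\bibitem{OpenAI} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint (2026), github.com/openai/math.

\bibitem{Reimer} D. Reimer, \emph{Proof of the van den Berg--Kesten conjecture}, Combin. Probab. Comput. 9 (2000), 27--32.

\bibitem{SW} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.

\bibitem{Sodin} S. Sodin, \emph{Positive temperature versions of two theorems on first-passage percolation}, arXiv:1301.7040.

\bibitem{Zerner} M. P. W. Zerner, \emph{Directional decay of the Green's function for a random nonnegative potential on $\Z^d$}, Ann. Appl. Probab. 8 (1998), 246--280.

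\end{thebibliography}

\end{document}
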